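\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\e{\epsilon}
\def\om{\omega}
\def\cR{\mathcal R}
\def\cP{\mathcal P}
\def\cN{\mathcal N}
\def\cD{\mathcal D}
\def\tH{\widetilde H}
\def\tO{\widetilde\Omega}
\def\be{\mathbf e}
\def\mren{m_{ren}}
\def\spec{\operatorname{spec}}

\begin{document}

\title[The Cherenkov threshold in non-relativistic QED]{The Cherenkov Threshold and the Divergence of the Renormalized Electron Mass in Non-Relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the mass shell of a spinless electron ends in translation-invariant non-relativistic QED, at fixed ultraviolet cutoff and small charge $g$. The velocity of the dressed electron reaches the speed of light at a finite momentum $p_c=1+O(g^2)$. Below $p_c$, the ground state energy is strictly convex and of class $C^2$. Above $p_c$, and up to any fixed power of $1/g$, it is exactly linear in $|p|$ and is not an eigenvalue. No infrared regularization is needed. In its absence, the renormalized mass diverges as $|p|\uparrow p_c$ with the critical exponent $\frac{2\alpha}{\pi}(1+o(1))$, where $\alpha$ is the fine structure constant. The proof is a renormalization group analysis in a frame moving with any velocity up to and including that of light.
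\end{abstract}

\maketitle

\subsubsection*{Conventions}
The speed of light, $\hbar$ and the bare electron mass are equal to $1$. We write $u=(0,0,1)$ and $k=(k_\perp,k_3)$. Inequalities between operators are meant in the sense of forms. The proof involves an exponent $\beta$ and a scale ratio $L$. Constants $c,C$ depend at most on $\beta$, and $c_L,C_L$ may also depend on $L$. First $L$ is chosen large, and then $g$ is chosen small.

\section{Definition of the model}

Let $\mathcal F$ be the bosonic Fock space over $L^2(\R^3\times\{+,-\})$, with vacuum $\Omega$. A photon is labeled by $\xi=(k,\lambda)$, and $\int d\xi=\sum_\lambda\int d^3k$. The real polarization vectors $\be(k,\pm)$ and $k/|k|$ form an orthonormal basis. Let $H_f$ and $P_f$ be the second quantizations of $|k|$ and $k$, and put
\begin{equation}\label{A}
A=A^++A^-,\qquad A^+=(A^-)^*=\int d\xi\,\frac{\kappa(|k|)}{|k|^{1/2}}\,\be(\xi)\,a^*(\xi).
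\end{equation}
At total momentum $p\in\R^3$, a spinless electron of charge $g$ coupled to the radiation field has the Hamiltonian
\[
H(p)=\tfrac12(p-P_f-gA)^2+H_f
\]
on $\mathcal F$. With the normalization \eqref{A}, the fine structure constant is $\alpha=4\pi^2g^2$.

The cutoff function $\kappa$ is measurable, $0\le\kappa\le1$, and $\kappa(r)=0$ for $r>1$. We call it \emph{infrared regular} if $\int_0^1\kappa(r)^2\,dr/r<\infty$. After a rescaling of $g$, this includes the cutoffs $\kappa_\sigma$, $\sigma>0$, of \cite{BCFS}. We call it \emph{unregularized} if $\kappa(r)\to1$ as $r\to0$. This is the physical case.

The ground state energy $E(p)=\inf\spec H(p)$ depends only on $|p|$, and we write $E(t)=E(tu)$ for $t\in\R$. As in \cite{BCFS}, the renormalized mass is
\[
\mren(p)=1/E''(|p|).
\]

\section{Statement of the main results}

\begin{theorem}\label{main}
Fix $0<\beta\le\frac12$. There are $g_0,C>0$, independent of $\kappa$, such that for $0<g<g_0$ there is a momentum $p_c$ with $1\le p_c\le1+Cg^2$ and the following properties.
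\begin{itemize}
\item \underline{A. Below the threshold.} The function $E$ is strictly convex and of class $C^2$ on $\{|p|<p_c\}$, and $1\le\mren(p)<\infty$ there. The velocity $E'(t)$ increases continuously from $0$ at $t=0$ to $1$ at $t=p_c$. If $\kappa$ is infrared regular, then $E(p)$ is an eigenvalue of $H(p)$ for all $|p|<p_c$.
\item \underline{B. Above the threshold.} For $p_c<|p|\le g^{-1/\beta}$,
\[
E(p)=E(p_c)+|p|-p_c,
\]
and $E(p)$ is not an eigenvalue of $H(p)$.
\item \underline{C. The critical exponent.} Let $\kappa$ be unregularized, and put $\gamma=8\pi g^2=2\alpha/\pi$. For every $\delta>0$ and all sufficiently small $g>0$, we have $p_c>1$, and there is $C'<\infty$ such that
\[
\frac1{C'}\,(p_c-|p|)^{-(1-\delta)\gamma}\le\mren(p)\le C'\,(p_c-|p|)^{-(1+\delta)\gamma}\qquad(|p|<p_c).
\]
\end{itemize}
\end{theorem}

\subsection{Discussion}
Bach, Chen, Fr\"ohlich and Sigal \cite{BCFS} bounded the renormalized mass for $|p|<\frac13$. Their bounds are uniform in the infrared regularization at $p=0$. The regularization was removed for small $p\ne0$ by Chen \cite{Ch} and by Fr\"ohlich and Pizzo \cite{FP}; see also \cite{CFP}. Without it, there is no ground state in Fock space where $\nabla E\neq0$ \cite{HH}. All these regularity results concern momenta well below $1$. The dependence of the mass on the ultraviolet cutoff, for which we refer to \cite{Fu}, is a separate question.

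It is expected in \cite[Section 2.1]{BCFS} that the mass shell ends at a critical momentum, where the eigenvalue is lost through Cherenkov radiation. The same picture is described in \cite{LMS}, where the absence of a ground state at large momentum is left open. The closest results known to us concern scalar fields. De Roeck, Fr\"ohlich and Pizzo \cite{DFP} exclude a mass shell embedded near the free parabola for $|p|>1$ in the massless Nelson model. Duerinckx and Shirley \cite{DS} treat massive bosons. Hinrichs and Lampart \cite{HL} bound the critical momentum of the Bose polaron from below, and Polzer \cite{Po} gives a criterion for the absence of ground states at large momentum in polaron models. Theorem \ref{main} establishes the threshold in non-relativistic QED and describes the mass shell all the way up to it. The threshold is not below $1$, as was suggested in \cite{BCFS}. We are not aware of an earlier prediction of the exponent in part C.

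\begin{remark}
The existence of $p_c$ is a quantum effect. In the classical Abraham model the momentum of a uniformly moving charge diverges as its velocity tends to $1$, so there is no threshold \cite{Sp}. Nor is the result accessible to expansions of finite order. For unregularized $\kappa$, the term of order $g^2$ in $1/\mren(p)$ behaves like $-8\pi g^2\log\frac1{1-|p|}$ as $|p|\uparrow1$. It is of order one when $1-|p|\approx e^{-1/\gamma}$.
\end{remark}

\begin{remark}
Part B covers momenta up to an arbitrary power of $1/g$. We do not prove it for all $|p|>p_c$ at a fixed value of $g$. The restriction enters only in Lemma \ref{Vh}. We also do not treat spin, or the resonance that is expected above $p_c$.
\end{remark}

\section{Strategy and organization of the proof}

\subsection{Fixing the velocity}
For $0\le v\le1$, we minimize $E(p)-vp_3$. In the moving frame, a photon has the energy $\om(k)=|k|-vk_3$. At $v=1$ this vanishes on a whole ray, so that photons of every momentum take part in the infrared problem. We must show that the minimum is nevertheless attained at a finite momentum.

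\subsection{The running mass}
We adjoin photon modes in shells $\e_{j+1}\le\om<\e_j$. At scale $j$, the bottom of the spectrum has a parabolic well of depth $\e_j$ and width $w_j=(m_j\e_j)^{1/2}$. The interaction is marginal at $v=1$: each shell multiplies $m_j$ by $1+O(g^2)$. Since $m_j$ is unbounded, estimates in terms of the bare mass do not suffice. We propagate instead a resolvent bound for complex momenta with imaginary part of order $w_j$, and we control the curvature of the well by Cauchy's estimate. The constants do not deteriorate, because each strip is much narrower than the previous one.

\subsection{Soft and hard photons}
Photons with $|k|\ll w_j$ have a logarithmically large coupling but hardly move the electron. We adjoin them in dyadic portions, and compare each time with a decoupled system. Photons with $|k|\gg w_j$ push the electron out of the well. They could still bind to it when $|p|>p_c$. Lemma \ref{vertex} provides the estimates that exclude this.

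\subsection{Relation to earlier methods}
Adjoining modes scale by scale is Pizzo's method \cite{Pi,FP}. The coherent displacement of soft photons goes back to Bloch and Nordsieck and to Fr\"ohlich \cite{Fr}. Complex momenta are the device of Combes and Thomas \cite{CT}. Bounding the velocity operator by comparing neighboring fibers is an idea used in \cite{HS,Fu}. We use analytic perturbation theory \cite{Ka}, but no result of the papers on the mass shell cited above.

Sections \ref{frame} and \ref{hyp} set up the induction, and Sections \ref{cons}--\ref{next} carry it out. Section \ref{flow} computes the flow of the mass. Section \ref{final} proves Theorem \ref{main}.

\section{The Hamiltonian in a moving frame}\label{frame}

Fix $v\in[0,1]$ and put $\om(k)=|k|-vk_3$. Unless stated otherwise, constants are independent of $v$, $g$, $\kappa$ and the scale. We have
\begin{equation}\label{geo}
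|k_\perp|^2\le2|k|\om,\qquad -k_3\le\om\le2|k|,\qquad|k|-k_3\le2\om .
\end{equation}
On the sphere $|k|=r$, the set $\{\om\le\mu\}$ therefore fills a solid angle of at most $4\pi\min(1,\mu/r)$. Hence, for $F\ge0$,
\begin{equation}\label{meas}
\int_{\om\le\mu}F(|k|)\frac{d\xi}{|k|}\le8\pi\mu\int_0^\infty F(r)\,dr .
\end{equation}
We put
\begin{equation}\label{rho}
\rho(\xi)=gv\,\kappa\,|k|^{-1/2}\be_3(\xi),\qquad\text{so that}\quad\rho^2\le2g^2\kappa^2\om|k|^{-2},\quad\int\frac{\rho^2}\om\le Cg^2 .
\end{equation}

For a set $\Sigma$ of photon momenta, let $H_\Sigma$ and $P_\Sigma$ be the second quantizations of $\om$ and $k$ on the Fock space of the modes in $\Sigma$. Let $A_\Sigma$ be the corresponding part of $A$. Define
\[
\Pi_\Sigma(q)=q-P_\Sigma-gA_\Sigma,\qquad K_\Sigma(q)=\tfrac12:\!\Pi_\Sigma(q)^2\!:+H_\Sigma-gvA_{\Sigma,3}.
\]
Wick ordering only removes a constant. Up to a constant, $K_{\R^3}(q)$ equals $H(q+vu)-vq_3$. For small $g$, the $K_\Sigma(q)$, $q\in\mathbb C^3$, form an analytic family of type (B) with form domain $D(P_f)\cap D(H_f^{1/2})$. They satisfy
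\begin{equation}\label{shift}
K_\Sigma(q+b)=K_\Sigma(q)+b\cdot\Pi_\Sigma(q)+\tfrac12b^2 .
\end{equation}
For real $q$, completing the square and using \eqref{rho} gives
\begin{equation}\label{apri0}
K_\Sigma(q)\ge\tfrac12\Pi_\Sigma(q)^2+\tfrac12H_\Sigma-Cg^2 .
\end{equation}
Adjoining a set $\Sigma$ to a disjoint set $\Sigma'$ gives
\begin{align}
K_{\Sigma'\cup\Sigma}(q)&=K_{\Sigma'}(q-P_\Sigma)+H_\Sigma+V_\Sigma,\label{adj}\\
V_\Sigma&=-\int_\Sigma d\xi\,\big(a^*(\xi)X(\xi,q-P_\Sigma)+X(\xi,q-P_\Sigma)a(\xi)\big)+\tfrac{g^2}2:\!A_\Sigma^2\!:,\nonumber
\end{align}
where $X=X_1+X_2$ has the \emph{scalar} and \emph{vector} parts
\[
X_1(\xi)=\rho(\xi),\qquad X_2(\xi,q)=g\kappa|k|^{-1/2}\be(\xi)\cdot\Pi_{\Sigma'}(q).
\]

\begin{lemma}\label{crude}
In \eqref{adj}, let $q$ be real and $\Sigma\subset\{\om<\mu\}$ with $\mu\le2$. If $q_3\le C_1$ and a unit vector has $\langle K_{\Sigma'\cup\Sigma}(q)\rangle\le C_1$, then $|\langle V_\Sigma\rangle|\le C_2g\mu^{1/3}$. Here $C_2$ depends only on $C_1$.
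\end{lemma}

\begin{proof}
Omit the index $\Sigma'\cup\Sigma$. By \eqref{apri0}, $\langle\Pi^2+H\rangle$ is bounded. So is $|\langle A_3\rangle|$, because $\int\kappa^2\be_3^2/(|k|\om)\le C$. Hence $\langle P_3\rangle$ is bounded above, and so is $\langle H_f\rangle\le\langle P_3+2H\rangle$. The bound on the solid angle gives $\int_\Sigma\kappa^2|k|^{-2}\le C\mu^{2/3}$. Thus $\|A^\pm_\Sigma(H_f+1)^{-1/2}\|\le C\mu^{1/3}$, and the claim follows.
\end{proof}

The scales and shells are
\[
\e_j=2L^{-j},\qquad S_j=\{\e_{j+1}\le\om<\e_j\},\qquad j\ge0 .
\]
Write $\e=\e_{j+1}$. By \eqref{geo}--\eqref{rho},
\begin{equation}\label{rhoint}
\int_{S_j}\rho^2F(|k|)\,d\xi\le C_Lg^2\e^2\int_{\e/2}^1F(r)\frac{dr}r .
\end{equation}
If $\Sigma\subset S_j$, and $|k|\le r_0$ wherever $\kappa\ne0$ in $\Sigma$, then \eqref{meas} gives
\begin{equation}\label{Abound}
\|A_\Sigma^\pm(H_\Sigma+\e)^{-1/2}\|\le C_Lr_0^{1/2}.
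\end{equation}

\begin{lemma}\label{fock}
Let $\Sigma\subset S_j$. Let $\cD\subset\R^3\times[\e/2,\infty)$ be invariant under $(q,\mu)\mapsto(q-k,\mu+\om(k))$ for $k\in\Sigma$. Suppose that positive operators $W(q,\mu)$ and operators $Y(\xi,q)$ satisfy, on $\cD$,
\[
\|W(q-k,\mu+\om(k))^{-1/2}Y(\xi,q)W(q,\mu)^{-1/2}\|\le h(\xi)\,(\e/\mu)^{1/2}.
\]
Then, for $(q,\mu)\in\cD$ and $\widehat W=W(q-P_\Sigma,\mu+H_\Sigma)$,
\[
\Big\|\widehat W^{-1/2}\int_\Sigma a^*(\xi)Y(\xi,q-P_\Sigma)\,d\xi\;\widehat W^{-1/2}\Big\|\le2\|h\|_{L^2(\Sigma)}.
\]
\end{lemma}

\begin{proof}
On states with $n$ photons in $\Sigma$, creation is $\sqrt{n+1}$ times a tensor product, followed by symmetrization. Symmetrization is a projection that commutes with $\widehat W$. Finally, $(n+1)\e\le2(\mu+H_\Sigma)$.
\end{proof}

\section{The renormalization group: induction hypothesis}\label{hyp}

Put $R=g^{-1/\beta}$ and $\theta=g^{1/3}$. We use the barriers
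\[
U_t(q)=\min\{1,\tfrac15(q_3-t)_+\}\quad(t\le R),\qquad U=U_R .
\]
They vanish in the region of interest, and they allow us to state all bounds for every $q$. By \eqref{geo},
\begin{equation}\label{leak}
U_t(q-P_\Sigma)\le U_t(q)+\tfrac15H_\Sigma .
\end{equation}

The data at scale $j$ are a number $G_j$, a point $q_j\in\R u$, and a diagonal matrix $M_j$ with $1\le M_j\le2^j$. We set
\[
m_j=(M_j)_{33},\qquad w_j=(m_j\e_j)^{1/2},\qquad|b|_j^2=\bar b\cdot M_j^{-1}b .
\]
The shell $S_j$ is divided into a soft and a hard part,
\[
S_j^s=\{k\in S_j:|k|\le g^{16}L^{-1/2}w_j\},\qquad S_j^h=S_j\setminus S_j^s .
\]
Indices $s$ and $h$ will refer to these sets. We define
\[
\Gamma_j=\int_{S_j^s}\frac{\rho^2}{\om},\qquad
\tH_s=\int_{S^s_j}\om\Big(a-\frac\rho\om\Big)^*\Big(a-\frac\rho\om\Big)d\xi,\qquad\tH_j=H_h+\tH_s .
\]
The operator $\tH_j$ has the simple eigenvalue $0$, with a coherent eigenvector $\tO_j$, and a gap $\e_{j+1}$. Finally, let
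\begin{gather*}
K_j(p)=K_{\{\om\ge\e_j\}}(p)+\sum_{i<j}\Gamma_i,\qquad\Pi_j=\Pi_{\{\om\ge\e_j\}},\qquad f_j(q)=\inf\spec K_j(q),\\
N_j^t(q)=K_j(q)-G_j+U_t(q),\qquad N_j=N_j^R,\qquad N_j(q,\mu)=N_j(q)+\mu,\\
\cR_j(p,\mu)=(K_j(p)-G_j+\mu)^{-1}.
\end{gather*}
The letters $q,y$ denote real vectors, and $p=q+iy$.

\begin{theorem}\label{ind}
There are absolute constants $\varrho\le\frac1{100}$ and $c_0=\varrho^2/300$ such that, for $L$ large and $g$ small, data can be chosen for all $j\ge0$ with the following properties.
\begin{itemize}
\item[(I)] $G_j$ is a simple eigenvalue of $K_j(q_j)$, and the rest of the spectrum lies in $[G_j+\e_j/2,\infty)$. At $q_j$, the function $f_j$ has gradient $0$ and Hessian $M_j^{-1}$.
\item[(II)] $\|\cR_j(q+iy,\mu)\|\le20/\mu$ if $\mu\ge\e_j$, $q_3\le q_{j,3}+w_j+\mu$ and $|y|_j\le\e_j^{1/2}/20$.
\item[(III)] $N_j(q)\ge c_0\e_j$ outside the real ball $B_j=\{q:|q-q_j|_j\le\varrho\,\e_j^{1/2}\}$.
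\item[(IV)] For $i<j$, the numbers
\[
\e_{i+1}^{-1}|G_{i+1}-G_i|,\qquad\e_{i+1}^{-1/2}|q_{i+1}-q_i|_i,\qquad\|M_iM_{i+1}^{-1}-1\|
\]
are at most $\theta$. Moreover, for all $q$ and $t\le R$,
\begin{equation}\label{comp}
N_{i+1}^t(q)\ge\tfrac12\big(N_i^t(q-P_{S_i})+\tH_i\big)-\theta\e_{i+1}.
\end{equation}
\end{itemize}
\end{theorem}

We first fix $\varrho$. By (I), the operator $T_j(p)=\e_j\cR_j(p,\e_j)$ has at $p=q_j$ the simple eigenvalue $1$, and the rest of its spectrum lies in $[0,\frac23]$. By (II) and Cauchy's estimate, $\|T_j(p)-T_j(q_j)\|\le C\e_j^{-1/2}|p-q_j|_j$ near $q_j$. Hence there is an absolute $\varrho$ with the following property. On the complex ball $|p-q_j|_j\le2\varrho\e_j^{1/2}$, the eigenvalue $f_j(p)$ and its projection $\cP_j(p)$ are analytic, and
\begin{equation}\label{band}
\begin{gathered}
|f_j-G_j|\le\e_j,\qquad\|\cP_j\|\le2,\qquad\|T_j(1-\cP_j)\|\le\tfrac34,\\
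\|M_j^{1/2}(\operatorname{Hess}f_j)M_j^{1/2}-1\|\le\tfrac12 .
\end{gathered}
\end{equation}
For $q\in B_j$, we denote a normalized ground state of $K_j(q)$ by $\Psi_j(q)$.

Together with (III), \eqref{band} gives
\begin{equation}\label{well}
N_j(q)\ge\min\{\tfrac14|q-q_j|_j^2,\,c_0\e_j\}\ge0 .
\end{equation}
In particular, $G_j\le f_j(0)\le\sum_i\Gamma_i\le Cg^2$. Thus \eqref{apri0} yields
\begin{equation}\label{apri}
\Pi_j(q)^2\le2(K_j(q)-G_j)+Cg^2 .
\end{equation}
By (IV), $|q_j|\le C\theta$, the ratio $w_{i+1}/w_i$ lies in $[\frac12L^{-1/2},2L^{-1/2}]$, and $|q_{j,3}-q_{i,3}|\le w_i$ for $i\le j$. Also, $\e_j\le2w_j$ and $w_j^2\le2^j\e_j$.

The operator $K_0$ contains no interaction, because $\om\ge2$ implies $|k|\ge1$. So (I)--(IV) hold for $j=0$ with $G_0=0$, $q_0=0$ and $M_0=1$. In Sections \ref{cons}--\ref{next}, we assume them up to scale $j$ and prove them at scale $j+1$.

\section{Proof of Theorem \ref{ind}: Vertex estimates}\label{cons}

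The first lemma bounds the cost of pushing the electron backward out of the well.

\begin{lemma}\label{left}
If $0\le s\le1$ and $q_3\le q_{j,3}-s$, then
\[
N_j(q)+\e_j\ge c_L\max\{\e_js/w_j,\;s^{9/4}\}.
\]
\end{lemma}

\begin{proof}
For $s\le4w_j$, this follows from $w_j^{9/4}\le C\e_j$. Otherwise, let $i\le j$ be the smallest index with $4w_i\le s$. Then $i\ge1$ and $s\le C_Lw_i$. Put $t=q_{j,3}-s$, so that $t\le q_{i,3}-3w_i$. Let $\Delta_l=\inf_{q'}\inf\spec N_l^t(q')$. It suffices to bound $\Delta_j$, since $N_j(q)=N^t_j(q)$.

On $B_i$, we have $U_t\ge c_0\e_i$. With (III), this gives $\Delta_i\ge c_0\e_i$. By \eqref{comp}, $\Delta_{l+1}\ge\frac12\Delta_l-\theta\e_{l+1}$. Hence
\begin{equation}\label{Delta}
\Delta_l\ge c_03^{i-l}\e_i\qquad(i\le l\le j).
\end{equation}
Since $s/w_j\le C_L(2L^{1/2})^{j-i}$, the first bound follows.

For the second, we claim that $\Delta_j\ge\frac12c_03^{-3i}\e_i$. For $j\le4i$, this is \eqref{Delta}. Let $j>l=4i$, and consider a unit vector with $\langle N_j^t(q')\rangle\le\frac14$. By \eqref{apri}, $U_t(q')<1$, so $q_3'\le t+5$. Apply Lemma \ref{crude} and \eqref{leak} to $\Sigma=\{\e_j\le\om<\e_l\}$. They give
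\[
\langle N_j^t(q')\rangle\ge\Delta_l-C\theta\e_l^{1/3}\ge c_03^{-3i}\e_i-C\theta L^{-i/3}\e_i,
\]
which proves the claim. Finally, $s^{9/4}\le C_L(2^i\e_i)^{9/8}\le C_L3^{-3i}\e_i$.
\end{proof}

We introduce
\begin{gather*}
\cD_j=\{(q,\mu):\mu\ge\e_{j+1}/2,\ q_3\le q_{j,3}+w_j+\mu\},\\
Z_j(q,k,\mu)=\mu^{1/2}N_j(q-k,\mu)^{-1/2}\,\Pi_j(q)\,N_j(q,\mu)^{-1/2}.
\end{gather*}

\begin{lemma}\label{local}
Let $(q,\mu)\in\cD_j$ and $|k|\le1$. Then
\begin{equation}\label{Z1}
\|Z_j(q,k,\mu)\|^2\le C\big(1+|k|^2\|N_j(q-k,\mu)^{-1}\|\big).
\end{equation}
If, in addition, $k\in S_j$ or $k\in[0,1]u$, then
\begin{equation}\label{Z2}
N_j(q-k,\mu)\ge c_L\max\{\mu,\;\e_j|k|/w_j,\;|k|^{9/4}\},\qquad\|Z_j(q,k,\mu)\|^2\le C_L|k|^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
For $\mu\ge1$, \eqref{Z1} follows from \eqref{apri}. For $\mu\le1$, the barrier vanishes within distance $2$ of $q$. By \eqref{shift} and \eqref{well}, we have $\pm b\cdot\Pi_j(q)\le N_j(q)+b^2/2$ for $|b|=\mu^{1/2}$. Hence $\|Z_j(q,0,\mu)\|\le C$. Moreover,
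\[
N_j(q)\le N_j(q)+N_j(q-2k)=2N_j(q-k)+k^2 .
\]
This proves \eqref{Z1}.

In \eqref{Z2}, we have $|k|\le k_3+2\e_j$. If $k_3\ge4(w_j+\mu)$, apply Lemma \ref{left} with $s=k_3/2\ge|k|/4$. Otherwise, $|k|\le8(w_j+\mu)$, and the maximum is at most $C_L\mu$. The bound on $Z_j$ now follows from \eqref{Z1}.
\end{proof}

The next lemma holds in all fibers, including those in front of the well.

\begin{lemma}\label{vertex}
For all $q$, all $|k|\le1$ and all $\mu\ge\e_j$, the following hold.
\begin{itemize}
\item[(a)] $\tau_j(k):=\e_j\sup_q\|N_j(q-k,\e_j)^{-1/2}N_j(q,\e_j)^{-1/2}\|\le1$. If $i\le j$ and $|k_3|\ge2w_i$, then $\tau_j(k)\le2^{i-j}$.
\item[(b)] $\|Z_j(q,k,\mu)\|\le L^{1/2}C^{j+1}$.
\item[(c)] $\int_0^1r^{-\beta}\|Z_j(q,ru,\mu)\psi\|^2dr\le C_L(\mu/\e_j)^\beta\|\psi\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound $\tau_j\le1$ is trivial. At scale $0$, (b) and (c) follow from \eqref{apri}. We pass from $i$ to $i+1\le j$. Let $\mu\ge\e_{i+1}$ and $P=P_{S_i}$. By \eqref{comp},
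\[
N_{i+1}(q,\mu)\ge\tfrac12\big(N_i(q-P,\mu)+\tH_i\big),\qquad\text{and}\quad\Pi_{i+1}(q)=\Pi_i(q-P)-gA_{S_i}.
\]
The displacement in $\tH_i$ shifts $A_{S_i}$ by at most $C_Lg\e_{i+1}^{1/2}$. By \eqref{Abound}, the term $gA_{S_i}$ therefore contributes at most $C_Lg\le1$ to $\|Z_{i+1}\|$. In the other terms, we replace $N_{i+1}(\cdot,\mu)$ by $N_i(\cdot-P,\mu)$, at the cost of a factor $2$. Then we treat $P$ as a number.

It remains to estimate the quantities at scale $i$ for $\mu\ge\e_{i+1}$. For $\mu\ge\e_i$, the induction hypothesis applies. For $\mu<\e_i$, we use
\begin{equation}\label{two}
N_i(q,\mu)\ge\frac\mu{\e_i}N_i(q,\e_i)\quad\text{for all }q,\qquad N_i(q,\mu)\ge\frac{c_0}2N_i(q,\e_i)\quad\text{for }q\notin B_i .
\end{equation}

(a) If $|k_3|\ge2w_i$, at least one of $q$ and $q-k$ lies outside $B_i$. Thus $\tau_{i+1}\le CL^{-1/2}\tau_i\le\tau_i/2$.

(b) If one of $q$ and $q-k$ lies outside $B_i$, then \eqref{two} gives $\|Z_i(q,k,\mu)\|\le C\|Z_i(q,k,\e_i)\|$. If both lie in $B_i$, then $|k|^2\le2^i\e_i$, and \eqref{Z1} gives $\|Z_i(q,k,\mu)\|^2\le C2^iL$. So the suprema $\zeta_i$ of $\|Z_i\|$ satisfy $\zeta_{i+1}\le C(\zeta_i+(2^iL)^{1/2})$.

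(c) Let $b_i$ be the best constant in (c) at scale $i$, and let $\|\psi\|=1$. For $\mu\ge\e_i$, the integral is at most $b_iL^{-\beta}(\mu/\e_{i+1})^\beta$. For $\mu<\e_i$, there are three cases.
\begin{itemize}
\item If $q\in B_i$, the integral is at most $C_L\int_0^1r^{-\beta-1/4}dr\le C_L$, by \eqref{Z2}.
\item If $q\notin B_i$, the values of $r$ with $q-ru\in B_i$ form an interval of length at most $w_i$. By the proof of (b), they contribute at most $Cw_i^{1/2}\zeta_i^2\le C_L$.
\item If $q\notin B_i$, the other values of $r$ contribute at most $Cb_i\mu/\e_i$, by the second bound in \eqref{two}. This is at most $Cb_iL^{-\beta}(\mu/\e_{i+1})^\beta$.
\end{itemize}
Hence $b_{i+1}\le CL^{-\beta}b_i+C_L$. For large $L$, the $b_i$ are bounded.
\end{proof}

We also need that small shifts of the momentum are harmless. If $|b|\le2$ and $|b_\perp|^2+|b_3|\le C_L\mu$, then
\begin{equation}\label{small}
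N_j(q+b,\mu)\le C_LN_j(q,\mu).
\end{equation}
For $b\perp u$, this follows from $N_j(q+b)+N_j(q-b)=2N_j(q)+b^2$. For $b\parallel u$, it follows from \eqref{shift} and \eqref{apri}.

\section{Proof of Theorem \ref{ind}: Real momenta}\label{real}

From now on, $\e=\e_{j+1}$, $w=(m_j\e)^{1/2}=L^{-1/2}w_j$ and $P=P_h+P_s$. We pass from $K_j$ to $K_{j+1}$ in three steps:
\begin{align*}
K'(p)&=K_j(p-P_h)+H_h+V_h,\\
K''(p)&=K'(p-P_s)+\tH_s,\\
K_{j+1}(p)&=K''(p)+V'(p),
\end{align*}
where
\[
V'(p)=-gA_s\cdot\Pi_j(p-P)+g^2A_s\cdot A_h+\tfrac{g^2}2:\!A_s^2\!:.
\]

\begin{lemma}\label{Vh}
Let $\cN=K_j(q-P_h)-G_j+U(q)+H_h+\e$. Then $\pm V_h\le C_Lg^{1/2}\cN$ for all $q$.
\end{lemma}

\begin{proof}
By \eqref{leak}, $\cN\ge\frac45\widehat N$, where $\widehat N=N_j(q-P_h,\e+H_h)$. The quadratic term is covered by \eqref{Abound}.

\emph{The scalar part.} For $\mu\ge\e$,
\[
\|N_j(q-k,\mu)^{-1/2}N_j(q,\mu)^{-1/2}\|\le\min\{\mu^{-1},\tau_j/\e\}\le(\tau_j/\mu\e)^{1/2}.
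\]
So Lemma \ref{fock} applies with $h=|\rho|\tau_j^{1/2}/\e$. If $k\in S_j$ and $|k|\ge6w_i$, then $k_3\ge2w_i$. Lemma \ref{vertex}(a) and \eqref{rhoint} now give $\|h\|^2\le C_Lg^2\log(1/g)$.

\emph{The vector part.} Let $\psi$ contain $n$ hard photons $\xi_1,\dots,\xi_n$, and let $\phi$ contain $n+1$ hard photons $\xi_0,\dots,\xi_n$. Put $q'=q-\sum_1^nk_l$ and $\mu=\e+\sum_1^n\om(k_l)$. We apply the Schwarz inequality with the weight $|k_0|^\beta/\sum_0^n|k_l|^\beta$. By the symmetry of $\phi$, this weight cancels the factor $n+1$. Thus $|\langle\phi,gA_h^+\cdot\Pi_j(q-P_h)\psi\rangle|^2$ is at most $\|\widehat N^{1/2}\phi\|^2$ times
\begin{equation}\label{col}
\int d\xi_0\cdots d\xi_n\,\frac{g^2\kappa(|k_0|)^2}{|k_0|^{1+\beta}}\sum_{l=0}^n|k_l|^\beta\;\big\|N_j(q'-k_0,\mu)^{-1/2}\Pi_j(q')\psi(\xi_1,\dots,\xi_n)\big\|^2 .
\end{equation}

Suppose first that $\sum_1^n|k_l|\le2R$ on the support of $\psi$. Since $n+1\le\mu/\e$, H\"older's inequality gives $\sum_0^n|k_l|^\beta\le(\mu/\e)^{1-\beta}(3R)^\beta$. By \eqref{geo} and \eqref{small}, we may replace $q'-k_0$ by $q'-|k_0|u$. We then use \eqref{meas} and Lemma \ref{vertex}(c), which extends to $\mu\ge\e$ at the cost of a factor $C_L$. The powers of $\mu/\e$ cancel. So \eqref{col} is at most
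\[
C_Lg^2R^\beta\|\widehat N^{1/2}\psi\|^2=C_Lg\|\widehat N^{1/2}\psi\|^2 .
\]

Suppose next that $\sum_1^n|k_l|>2R$. By \eqref{geo}, this sum is at most $q_3-q_3'+2H_h$. Hence $q_3\ge R+5$, or $q_3'\le-2$, or $H_h\ge1$. In each case $\cN\ge c_L$, by \eqref{apri} and Lemma \ref{left}. Therefore $\|\Pi_j(q-P_h)\psi\|\le C_L\|\cN^{1/2}\psi\|$. We conclude with the bound \eqref{Abound} for $A_h^-\phi$.

The two regions are invariant under $\cN$. Summing over them and over $n$ completes the proof.
\end{proof}

Since $U_t\ge U$, Lemma \ref{Vh} and \eqref{leak} give
\[
K'(q)-G_j+U_t(q)\ge\tfrac34\big(N_j^t(q-P_h)+H_h\big)-C_Lg^{1/2}\e .
\]
Only soft photons with $k_3<0$ contribute positively to $-P_{s,3}$, and they have $|k|\le\e_j$. Their energy is at most $2\tH_s+C_Lg^2\e$, by \eqref{rhoint}. Hence $U_t(q-P_s)\le U_t(q)+\frac25\tH_s+C_Lg^2\e$, and
\begin{equation}\label{Kpp}
K''(q)-G_j+U_t(q)\ge\tfrac35\big(N_j^t(q-P)+\tH_j\big)-C_Lg^{1/2}\e .
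\end{equation}

We turn to $V'$. By Lemma \ref{fock}, Lemma \ref{vertex}(b) and \eqref{Abound}, its form bound relative to $N_j(q-P,\e+H_{S_j})$ is at most $C_LC^jg(g^{16}w)^{1/2}$. By \eqref{rhoint}, $H_s\le2\tH_s+2\Gamma_j\le2\tH_s+C_L(j+1)\e$. With \eqref{Kpp}, we obtain
\begin{equation}\label{Vp}
\pm V'(q)\le\vartheta_j\big(K''(q)-G_j+U(q)+\e\big),
\end{equation}
where
\[
\vartheta_j=C_L(j+1)C^jg^9w^{1/2}\le C_Lg^94^{-j}\e^{1/8}.
\]
Therefore,
\begin{equation}\label{comp0}
K_{j+1}(q)-G_j+U_t(q)\ge\tfrac12\big(N_j^t(q-P)+\tH_j\big)-C_Lg^{1/2}\e .
\end{equation}

\section{Proof of Theorem \ref{ind}: Complex momenta}\label{cplx}

For $a\le10$, let
\[
D(a)=\{(q,\mu):\mu\ge\e/2,\ q_3\le q_{j,3}+aw+\mu\}\subset\cD_j .
\]
This set is invariant under $(q,\mu)\mapsto(q-k,\mu+\om(k))$. On it, $U(q)\le\mu/5$, so that $K_j(q)-G_j+\mu\ge\frac45N_j(q,\mu)$. We say that a family $K(p)$ has the property $\mathbf B(a,b,\Lambda)$ if
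\[
\|(K(q+iy)-G_j+\mu)^{-1}\|\le\Lambda/\mu\qquad\text{for }(q,\mu)\in D(a),\ |y|_j\le b\,\e^{1/2}.
\]
We denote these resolvents for $K'$, $K''$ and $K_{j+1}$ by $\cR'$, $\cR''$ and $\cR'''$.

\begin{lemma}\label{regen}
$K_j$ has the property $\mathbf B(10,\frac12,8)$.
\end{lemma}

\begin{proof}
Let $\mu\ge\e_j$. By (II), the function $\zeta\mapsto\cR_j(q+\zeta y,\mu)$ is analytic and bounded by $20/\mu$ for $|\zeta|\le L^{1/2}/10$. Hence
\[
\|\cR_j(q+iy,\mu)-\cR_j(q,\mu)\|\le CL^{-1/2}/\mu,\qquad\text{while}\quad\|\cR_j(q,\mu)\|\le5/(4\mu).
\]

For $\mu<\e_j$, we have $U(q)=0$. We use
\[
\cR_j(p,\mu)=\e_j^{-1}T_j(p)\big(1-(1-\mu/\e_j)T_j(p)\big)^{-1}.
\]
If $q\notin B_j$, then $0\le T_j(q)\le(1+c_0)^{-1}$ and $\|T_j(p)-T_j(q)\|\le CL^{-1/2}$. So $\|\cR_j(p,\mu)\|\le\mu^{-1}+CL^{-1/2}\e_j^{-1}$. If $q\in B_j$, then \eqref{band} gives $\operatorname{Re}f_j(p)\ge G_j-\frac34|y|_j^2\ge G_j-\mu/2$. The range of $\cP_j(p)$ then contributes at most $4/\mu$, and its complement at most $3/\e_j$.
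\end{proof}

Put $d=2^j\e$, so that $|y|^2\le d$ in all strips below. Let $K$ be one of our families, with resolvent $\cR(p,\mu)$, and let $N_*=K(q)-G_j+\mu+d$. Suppose that $K(q)-G_j+\mu\ge\nu/2>0$ and $\|\cR(p,\mu)\|\le10/\nu'$. Then
\begin{equation}\label{gard}
\|N_*^{1/2}\cR(p,\mu)N_*^{1/2}\|\le C\Big(1+\frac{d^2}{(\nu+d)\nu'}\Big).
\end{equation}
Indeed, the real part of $K(p)-G_j+\mu+d$ is $N_*-y^2/2\ge N_*/2$. So $\cR_*=\cR(p,\mu+d)$ satisfies $\|N_*^{1/2}\cR_*N_*^{1/2}\|\le2$. Now \eqref{gard} follows from $\cR=\cR_*+d\,\cR_*^2+d^2\cR_*\cR\cR_*$.

\subsection{Hard photons}\label{hard}
Let $(q,\mu)\in D(9)$ and $|y|_j\le\e^{1/2}/4$. Define
\[
\nu(q,\mu)=\inf\{\inf\spec N_j(q',\mu):q'_3\le q_3+w\}\ge\mu,\qquad\nu'=\mu^{2/3}\nu^{1/3}.
\]
The function $\zeta\mapsto\cR_j(q+\zeta y,\mu)$ is bounded by $8/\mu$ on the disc $|\zeta|\le2$, and by $8/\nu$ on its real diameter. In the upper half disc, the diameter has harmonic measure $1-\frac4\pi\arctan\frac12>\frac13$ at $\zeta=i$. The two-constants theorem gives $\|\cR_j(p,\mu)\|\le8/\nu'$. We set
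\[
W(q,\mu)=\lambda(q,\mu)N_j(q,\mu+d),\qquad\lambda^{-1}=1+\frac{d^2}{(\nu+d)\nu'} .
\]
By \eqref{gard} and the definitions,
\begin{equation}\label{W}
\|W^{1/2}\cR_j(p,\mu)W^{1/2}\|\le C,\qquad W\ge\nu'/2\ge\mu/2,\qquad\lambda^{-1}\le1+d/\mu .
\end{equation}

Let $k\in S_j$, $|k|\le1$ and $\mu'\ge\mu$. By \eqref{Z2},
\[
\nu'(q-k,\mu')\ge c_L\e(1+|k|/w)^{1/3},\qquad\lambda(q-k,\mu')^{-1}\le C_L|k|^{-1/4}.
\]
To see the second bound, note that $\lambda^{-1}\le C_L$ if $|k|^{9/4}\ge4^j\e$. Otherwise, $\lambda^{-1}\le1+2^{j+1}\le C|k|^{-1/4}$.

We apply \eqref{Z2} at $(q,\mu+d)$ to $\Pi_j(p)=\Pi_j(q)+iy$, and use $|y|^2\le d$. Together with the last two displays, this gives
\begin{equation}\label{hh}
\|W(q-k,\mu')^{-1/2}X_l(\xi,p)W(q,\mu)^{-1/2}\|\le h_l(\xi)(\e/\mu)^{1/2},\qquad l=1,2,
\end{equation}
where
\[
h_1=C_L|\rho|\,\e^{-1}(1+|k|/w)^{-1/6},\qquad h_2=C_Lg\kappa|k|^{-3/4}\e^{-1/2}.
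\]
On $S_j^h$, \eqref{rhoint} and \eqref{meas} yield $\|h_1\|^2\le C_Lg^2\log(1/g)$ and $\|h_2\|^2\le C_Lg^2$.

Lemma \ref{fock} now bounds the creation part of $V_h$ relative to $\widehat W$. The annihilation part is the adjoint of the creation part at $\bar p$. The quadratic part is covered by \eqref{Abound} and \eqref{W}. So the Neumann series converges, and
\begin{equation}\label{Rh}
\|\cR'(p,\mu)-\cR_j(p-P_h,\mu+H_h)\|\le C_Lg(\log(1/g))^{1/2}/\mu .
\end{equation}
In particular, $K'$ has the property $\mathbf B(9,\frac14,9)$. The same argument applies if the charge in $V_h$ is replaced by a complex number $z$ with $|z|\le z_0=c_L(\log(1/g))^{-1/2}$. The prefactor $g$ in \eqref{Rh} is then replaced by $|z|$.

\subsection{Soft photons}
By \eqref{geo},
\begin{equation}\label{kj}
|k|_j^2\le\e(|k|/w)^2+2L\e|k|\le C_L\e|k|/w\qquad(k\in S_j,\ |k|\le w).
\end{equation}
Let $\chi_j=\sup\{|k|/w:k\in S_j^s\}\le g^{16}$, with $\chi_j=0$ if $S_j^s$ is empty. We divide $S_j^s$ into the finitely many sets $\Sigma_l$, $l\ge0$, on which $2^{-l-1}\chi_j<|k|/w\le2^{-l}\chi_j$. On $\Sigma_l$, we have $|k|_j\le\delta_l^2\e^{1/2}$ with $\delta_l=C_L(2^{-l}\chi_j)^{1/4}$. Also, $\|\rho\|_{L^2(\Sigma_l)}\le C_Lg\e$. Let $\tH_l$ be the part of $\tH_s$ that belongs to $\Sigma_l$.

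\begin{lemma}\label{soft}
Suppose that $K$, with resolvent $\cR$, has the property $\mathbf B(a,b,\Lambda)$, where $\Lambda\le10$. Then $K^+(p)=K(p-P_{\Sigma_l})+\tH_l$ has the property $\mathbf B(a-\delta_l,b-\delta_l,\Lambda+C\delta_l^{1/4})$. In the smaller region, its resolvent satisfies
\begin{equation}\label{softdiff}
\|\cR^+(p,\mu)-\cR(p,\mu+\tH_l)\|\le C\delta_l/\e .
\end{equation}
\end{lemma}

\begin{proof}
Write $\delta=\delta_l$, $H=H_{\Sigma_l}$ and $Y=\tH_l-H$. Then $\|Y(\mu+H)^{-1}\|\le C_Lg(\e/\mu)^{1/2}$. Put
\[
r_1=\cR(p-P_{\Sigma_l},\mu+H),\qquad r_0=\cR(p,\mu+H).
\]
Both commute with $H$ and are bounded by $\Lambda/(\mu+H)$. Hence $Yr_i$ and $r_iY$ have norm at most $C_Lg(\e/\mu)^{1/2}\le\frac12$. Thus $\cR^+=(1+r_1Y)^{-1}r_1$ and $\cR(p,\mu+\tH_l)=r_0(1+Yr_0)^{-1}$. Their difference is
\[
(1+r_1Y)^{-1}(r_1-r_0)(1+Yr_0)^{-1}.
\]
On a configuration of $n$ photons, $|P_{\Sigma_l}|_j\le n\delta^2\e^{1/2}$ and $H\ge n\e$. The Schwarz lemma on the ball of radius $\delta\e^{1/2}$ about $p$ gives $\|r_1-r_0\|\le2\Lambda n\delta/(\mu+H)\le C\delta/\e$. For $n\delta>1$, this bound is trivial. This proves \eqref{softdiff}.

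By the spectral theorem, $\|\cR(p,\mu+\tH_l)\|\le\Lambda/\mu$. So \eqref{softdiff} gives the asserted bound on $\cR^+$ for $\mu\le\e\delta^{-1/2}$. For larger $\mu$, it follows from $\|r_1Y\|\le\delta^{1/4}$.
\end{proof}

We apply the lemma successively to all $\Sigma_l$. Since $\sum_l\delta_l^{1/4}\le C_Lg$, the family $K''$ has the property $\mathbf B(8,\frac18,\frac{19}2)$. Moreover,
\[
\|\cR''(p,\mu)-\cR'(p,\mu+\tH_s)\|\le C_L\chi_j^{1/4}/\e .
\]

It remains to add $V'(p)=V'(q)-igy\cdot A_s$. By \eqref{Kpp}, $K''(q)-G_j+\mu\ge\mu/2$ on $D(8)$. So \eqref{gard}, with $\nu=\nu'=\mu$, gives $\|N_*^{1/2}\cR''N_*^{1/2}\|\le C2^j$. By \eqref{Vp}, \eqref{Abound} and $|y|^2\le d$, we have $\|N_*^{-1/2}V'(p)N_*^{-1/2}\|\le C\vartheta_j$. The Neumann series gives $\|\cR'''-\cR''\|\le C4^j\vartheta_j/\mu$.

We conclude that $K_{j+1}$ has the property $\mathbf B(8,\frac18,10)$, and that in this region
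\begin{equation}\label{eta}
\|\cR'''(p,\mu)-\cR'(p,\mu+\tH_s)\|\le\frac{\eta_j}\e,\qquad\eta_j=C_L\big(\chi_j^{1/4}+g^9\e^{1/8}\big)\le C_Lg^4 .
\end{equation}

\section{Proof of Theorem \ref{ind}: The next scale}\label{next}

Consider the operators
\[
T^0(p)=\e\,\cR_j(p-P_h,\e+\tH_j),\qquad T'(p)=\e\,\cR'(p,\e+\tH_s),\qquad T(p)=\e\,\cR'''(p,\e).
\]
They are analytic and bounded by $10$ for $|p-q_j|_j\le\e^{1/2}/8$. By \eqref{Rh} and \eqref{eta}, they differ by at most $C_Lg^{1/2}$. The selfadjoint operator $T^0(q_j)$ has the simple eigenvalue $1$, with eigenvector $\Psi_j(q_j)\otimes\tO_j$. The rest of its spectrum lies in $[0,\frac59]$, by (I) and \eqref{leak}.

Hence there is a small absolute constant $\varrho'$ such that each of the three operators has a simple isolated eigenvalue near $1$ on the complex ball
\[
B'=\{p:|p-q_j|_j\le\varrho'\e^{1/2}\}.
\]
These eigenvalues correspond to the analytic continuations $f_j$, $f^h$ and $f_{j+1}$ of the ground state energies of $K_j$, $K'$ and $K_{j+1}$. On $B'$,
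\begin{equation}\label{df}
|f^h-f_j|\le C_Lg^{1/2}\e,\qquad|f_{j+1}-f^h|\le C\eta_j\e .
\end{equation}

By \eqref{band}, Cauchy's estimate and the inverse function theorem, $f_{j+1}$ has a unique real critical point $q_{j+1}$ near $q_j$. We put $G_{j+1}=f_{j+1}(q_{j+1})$ and $M_{j+1}^{-1}=\operatorname{Hess}f_{j+1}(q_{j+1})$. The three numbers in (IV) are at most $C\e^{-1}\sup_{B'}|f_{j+1}-f_j|\le\theta$. For the last two, a constant may first be subtracted from $f_{j+1}-f_j$.

By symmetry under rotations about $u$, the point $q_{j+1}$ lies on $\R u$ and $M_{j+1}$ is diagonal. By \eqref{shift}, $f_{j+1}(q)-q^2/2$ is concave, so $M_{j+1}\ge1$. The gap of $T^0$ gives (I). The property $\mathbf B(8,\frac18,10)$ gives (II). The inequality \eqref{comp0} gives \eqref{comp}.

It remains to prove (III). Let $q\notin B_{j+1}$, so that $|q-q_j|_j\ge\frac12\varrho\e^{1/2}$. Let $F$ be the spectral projection for $|P|_j>\frac14\varrho\e^{1/2}$, and let $Q$ be the projection onto $\tO_j$. By \eqref{well},
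\[
N_j(q-P)+\tH_j\ge\frac{\varrho^2\e}{64}(2-F-Q)\ge\frac{\varrho^2\e}{64}\big(1-\|FQ\|\big).
\]
Markov's inequality, \eqref{kj} and \eqref{rhoint} give
\[
\|FQ\|^2\le C\e^{-1/2}\int_{S_j^s}|k|_j\frac{\rho^2}{\om^2}\le C_Lg^2\le\frac14 .
\]
By \eqref{comp}, $N_{j+1}(q)\ge(\varrho^2/256-\theta)\e\ge c_0\e$. This proves Theorem \ref{ind}. \qed

\section{The flow of the mass}\label{flow}

\begin{lemma}\label{second}
On $B'$, with $\varrho'$ decreased if necessary,
\[
f_{j+1}=f_j+g^2\varphi_j+O(C_Lg^3\e),\qquad|\varphi_j(p)-\varphi_j(q_j)|\le C_L\e,
\]
where
\begin{equation}\label{phi}
g^2\varphi_j(p)=-\int_{S_j^h}d\xi\,\operatorname{tr}\Big[\cP_j(p)X(\xi,p)\,\cR_j\big(p-k,\om+G_j-f_j(p)\big)X(\xi,p)\cP_j(p)\Big].
\end{equation}
Consequently, $|q_{j+1}-q_j|_j\le C_Lg^2\e^{1/2}$ and $|m_{j+1}/m_j-1|\le C_Lg^2$.
\end{lemma}

\begin{proof}
Replace the charge in $V_h$ by $z$. By Section \ref{hard}, the eigenvalue $f^h$ is analytic for $|z|\le z_0$ and differs from $f_j$ by at most $C\e$. It is even in $z$, because photon parity reverses the sign of $z$. Its coefficient of $z^2$ is $\varphi_j$, and the remainder at $z=g$ is $O(\e g^4z_0^{-4})$. With \eqref{df}, this proves the expansion.

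Since $|f_j(p)-G_j|\le\varrho'^2\e$ on $B'$, the bounds \eqref{W} for $\mu=\om$ persist for the resolvent in \eqref{phi}. They also give $\|W(q,\e)^{1/2}\cP_j(p)\|\le C\e^{1/2}$, and the same bound with the factors in reverse order. By \eqref{hh}, the term of the integrand with $X_l$ and $X_{l'}$ is therefore at most $C\e h_lh_{l'}$. We have
\begin{equation}\label{h12}
\int_{S_j}h_1h_2\le C_Lg^2w^{1/6},\qquad\int_{S_j\cap\{|k|\le r_0\}}h_2^2\le C_Lg^2r_0^{1/2}.
\end{equation}
So the terms that contain $X_2$ contribute at most $C_L\e$ to $\varphi_j$.

The remaining term of \eqref{phi} is $-\int_{S_j^h}\rho^2I(k,p)\,d\xi$, where
\[
I(k,p)=\operatorname{tr}\big[\cP_j(p)\cR_j(p-k,\om+G_j-f_j(p))\big].
\]
We have $|I|\le C_L\e^{-1}(1+|k|/w)^{-1/3}$. If $p-k$ is replaced by $p$, the trace becomes $1/\om$. By Cauchy's estimate and \eqref{kj}, $|I-1/\om|\le C_L\e^{-1}(|k|/w)^{1/2}$ for $|k|\le w$. Thus
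\begin{equation}\label{dom}
|I(k,p)-I(k,q_j)|\le C_L\e^{-1}\min\{(|k|/w)^{1/2},\,(|k|/w)^{-1/3}\}.
\end{equation}
Now \eqref{rhoint} completes the proof.
\end{proof}

The parameter
\[
\sigma_j=(1-v)w_j/\e_j
\]
measures whether scale $j$ can distinguish $v$ from $1$. For $v<1$, the ratio $\sigma_{j+1}/\sigma_j$ lies in $[\frac12L^{1/2},2L^{1/2}]$.

\begin{lemma}\label{anom}
Let $\kappa$ be unregularized, and fix $L$. Along every sequence of triples $(g,v,j)$ with $g\to0$, $j\to\infty$ and $\sigma_j\to0$,
\[
g^{-2}\,(m_{j+1}/m_j-1)\to4\pi\log L .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the electron at scale $j$ is asymptotically free.} We claim that there are unit vectors $\Phi$ with the following property. If $q=q_j+swu+o(\e^{1/2})$ with a fixed $s\le1$, then the spectral measure of $(K_j(q)-G_j)/\e$ in $\Phi$ converges weakly to the point mass at $s^2/2$.

Fix a large $n$ and put $i=j-n$. Then $q\in B_i$. By \eqref{band}, Cauchy's estimate and (IV),
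\[
\|\cP_i(q)-\cP_i(q_i)\|=O(L^{-n/2}),\qquad f_i(q)-G_j=\e\big(s^2/2+O(L^{-n/2})+o(1)\big).
\]
In each of the $n$ steps from $i$ to $j$, we have $\|T(q)-T^0(q)\|\to0$, by \eqref{Rh} and \eqref{eta}. On vectors of the form $\psi\otimes\tO_l$, the operator $T^0(q)$ of step $l$ acts as $\e_{l+1}\cR_l(q,\e_{l+1})$. By induction on $l$, the spectral measure of $K_j(q)$ in $\Psi_i(q)\otimes\tO_i\otimes\dots\otimes\tO_{j-1}$ concentrates within $o(\e)$ of $f_i(q)$. The claim follows with $\Phi=\Psi_i(q_i)\otimes\tO_i\otimes\dots\otimes\tO_{j-1}$, if we let $n\to\infty$ sufficiently slowly.

\emph{Step 2: the limit of $\varphi_j$.} Let $p=q_j+swu$, with $s$ real and $|s|\le\varrho'$. By Step 1 and the gap in \eqref{band},
\[
|\langle\Phi,\Psi_j(p)\rangle|\to1,\qquad F(s):=(f_j(p)-G_j)/\e\to s^2/2 .
\]
Let $|k|=rw$ and $\om=x\e$, with $r$ and $x$ fixed. By \eqref{geo}, $k=rwu+o(\e^{1/2})$. Step 1 at $q=p-k$ gives
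\[
\e I(k,p)\to(x+r^2/2-sr)^{-1}.
\]
After integration over the azimuthal angle,
\[
g^{-2}\sum_\lambda\rho^2\,d^3k=2\pi v\,\kappa^2\,\frac{|k_\perp|^2}{|k|^2}\,d|k|\,d\om .
\]
Since $\sigma_j\to0$ and $\e/w\to0$, we have $v\to1$ and $|k_\perp|^2=2|k|\om(1+o(1))$.

The terms with $X_2$ contribute $o(\e)$ to $\varphi_j(p)$. By \eqref{h12}, it suffices to check this for the term with two factors $X_2$, in a fixed range $|k|\ge r_0$. There, \eqref{Z2} and \eqref{apri} bound the contribution by
\[
C_L\e\,r_0^{-9/4}\|\Pi_j(p)\Psi_j(p)\|^2\le C_L\e\,r_0^{-9/4}(g^2+\e).
\]
By \eqref{dom} and dominated convergence,
\[
\frac{\varphi_j(p)-\varphi_j(q_j)}\e\to\varphi(s):=-4\pi\int_1^Lx\,dx\int_0^\infty\frac{dr}r\Big[\frac1{x+r^2/2-sr}-\frac1{x+r^2/2}\Big].
\]

\emph{Step 3: the curvature.} Both $F$ and $\e^{-1}(\varphi_j-\varphi_j(q_j))$ are bounded on the complex disc $|s|\le\varrho'$. By Vitali's theorem, they converge near $s=0$ with all derivatives. We have $F''(0)=1$ and $F'''\to0$. By Lemma \ref{second}, the point $q_{j+1}$ corresponds to $s=O(g^2)$. Hence $m_j/m_{j+1}=1+g^2\varphi''(0)+o(g^2)$. Finally,
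\[
\varphi''(0)=-8\pi\int_1^Lx\,dx\int_0^\infty\frac{r\,dr}{(x+r^2/2)^3}=-4\pi\log L .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

\subsection{Removing the infrared cutoff}
For each $v$, the limits $q_*=\lim q_j$ and $G_*=\lim G_j$ exist. By Lemma \ref{second}, $|q_*|\le C_Lg^2$. Up to $\sum_{i<j}\Gamma_i$, the form of $K_j(q)$ is the restriction of the form of $K_{\R^3}(q)$ to vectors without photons in $\{\om<\e_j\}$. The union of these subspaces is a form core. Hence
\[
f_j(q)\to f(q):=\inf\spec K_{\R^3}(q)+\sum_i\Gamma_i=E(q+vu)-vq_3+\text{const}.
\]
By concavity, $f_j(q)\le G_j+\frac12|q-q_j|^2$.

Put $p(v)=v+q_{*,3}$. Passing to the limit in this inequality, in \eqref{well} and in Lemma \ref{left}, we find for $t\le R$
\begin{equation}\label{support}
c_L\min\{1,(p(v)-t)_+\}^{9/4}\le E(t)-E(p(v))-v(t-p(v))\le\tfrac12(t-p(v))^2 .
\end{equation}
In particular, $E'(p(v))=v$. Let $v<v'$. We add \eqref{support} for $v$ at $t=p(v')$ and for $v'$ at $t=p(v)$. This gives
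\[
(v'-v)\big(p(v')-p(v)\big)\ge c_L\min\{1,|p(v')-p(v)|\}^{9/4}.
\]
So $p(\cdot)$ is continuous and nondecreasing. It is injective, because $E'(p(v))=v$. Since $E$ is even, \eqref{support} at $t=-p(v)$ gives $p(0)\le0$, and $p(v)\ge0$ for $v>0$. Hence $p(0)=0$. We define
\[
p_c=p(1)\le1+C_Lg^2 .
\]
Then $E'$ is a continuous increasing bijection of $[0,p_c]$ onto $[0,1]$.

\subsection{Proof of part A}
If $\sigma_j\ge L^{1/2}g^{-16}$, then $S_j^h$ is empty, because $|k|\le\e_j/(1-v)$ on $S_j$. In that case $K'=K_j$ and $\chi_j\le L^{1/2}/\sigma_j$. By \eqref{eta} and \eqref{df},
\begin{equation}\label{tail}
\text{the three numbers in (IV), for $i=j$, are at most }C\eta_j\le C_L(\sigma_j^{-1/4}+\e_j^{1/8}).
\end{equation}

Fix $v_1<1$ and let $v\le v_1$. In this subsection, $C'$ and the constants in $O(\cdot)$ may depend on $v_1$, $g$ and $L$. Since $\sigma_j\ge(1-v)\e_j^{-1/2}$, we have $\eta_j\le C'\e_j^{1/8}$ for large $j$. Therefore $m_j$ has a limit $m(v)\in[1,C']$, and
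\begin{equation}\label{rates}
|m_j-m(v)|\le C'\e_j^{1/8},\qquad|q_j-q_*|\le C'\e_j^{5/8},\qquad|G_j-G_*|\le C'\e_j^{9/8}.
\end{equation}

We claim that, for small $s>0$,
\begin{equation}\label{taylor}
\Big|E(p(v)-s)-E(p(v))+vs-\frac{s^2}{2m(v)}\Big|\le C's^{2+1/31}.
\end{equation}
Choose $j$ with $\e_{j+1}^{31/60}<s\le\e_j^{31/60}$. Let $l$ be the first index with $\e_l\le\e_j^{21/20}$, and put $q=q_*-su$.

Let $|q'-q|\le C'\e_j$ and $j\le i<l$. Then $q'\in B_j$ and $q_3'\le q_{*,3}$. Comparing the norms of the two resolvents in \eqref{eta}, at scale $i$ and with $\mu=\e_j$, we get
\[
\Big|\frac1{f_{i+1}(q')-G_i+\e_j}-\frac1{f_i(q')-G_i+\e_j}\Big|\le C'\e_i^{-7/8}.
\]
Both denominators are positive and at most $C'\e_j$. Summing over $i$ gives
\[
|f_l(q')-f_j(q')|\le C'\e_j^2\e_l^{-7/8}\le C'\e_j^{21/20}.
\]

Now adjoin all remaining modes, $\Sigma=\{\om<\e_l\}$. We have $\int_\Sigma|k|^{-1}\om^{-1}\le C'\e_l$ and $\int_\Sigma|k|^{-1}\le C'\e_l^2$. With \eqref{apri}, this gives
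\[
\pm V_\Sigma\le\tfrac12H_\Sigma+C'\e_l\big(K_l(q-P_\Sigma)-G_l+1\big),\qquad\sum_{i\ge l}\Gamma_i\le C'\e_l .
\]
Moreover, $|P_\Sigma|\le C'H_\Sigma$ and $K_l(q-P_\Sigma)-G_l\ge-H_\Sigma/5$. Since $f_l(q)-G_l\le C'\e_j$, only configurations with $H_\Sigma\le C'\e_j$ matter for the infimum. Thus
\[
\inf_{|q'-q|\le C'\e_j}f_l(q')-C'\e_l\le f(q)\le f_l(q)+C'\e_l .
\]
On $B_j$, we have $|\nabla f_j|\le C'\e_j^{1/2}$. It follows that $f(q)=f_j(q)+O(\e_j^{21/20})$. The third derivatives of $f_j$ on $B_j$ are $O(\e_j^{-1/2})$. With \eqref{rates}, we obtain
\[
f(q)=G_*+\frac{s^2}{2m(v)}+O(\e_j^{21/20}).
\]
This is \eqref{taylor}, since $f(q_*)=G_*$.

Let $v<v'\le v_1$, and let $s=p(v')-p(v)$ be small. By \eqref{taylor}, the quadratic approximations of $E$ at $p(v)$ and at $p(v')$ differ by $O(s^{2+1/31})$ on $[p(v)-s,p(v)]$. Comparing their first and second derivatives gives
\[
v'-v=\frac s{m(v')}+O(s^{1+1/31}),\qquad\frac1{m(v)}-\frac1{m(v')}=O(s^{1/31}).
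\]
Hence $E\in C^2([0,p_c))$ and $E''(p(v))=1/m(v)\in(0,1]$. As $E'(0)=0$, the radial function $E$ is $C^2$ and strictly convex on $\{|p|<p_c\}$. Moreover, $1=\int_0^{p_c}E''\le p_c$.

Finally, let $\kappa$ be infrared regular and $v<1$. Then $\rho/\om\in L^2$. So, for large $j$, the product $\tO_{\ge j}=\bigotimes_{i\ge j}\tO_i$ is a Fock vector, and $\|\tO_{\ge j}-\Omega\|\to0$. We have $q_*\in B'$. By \eqref{eta}, phases can be chosen so that
\[
\|\Psi_{j+1}(q_*)-\Psi_j(q_*)\otimes\tO_j\|\le C\eta_j .
\]
Thus $\Psi_j(q_*)\otimes\tO_{\ge j}$ is a Cauchy sequence, and $\Psi_j(q_*)\otimes\Omega$ has the same limit. The latter vectors form a minimizing sequence for $K_{\R^3}(q_*)$. By lower semicontinuity of the form, the limit is a ground state of $H(p(v)u)$.

\subsection{Proof of part B}
For $v=1$, \eqref{support} gives $E(t)\ge E(p_c)+t-p_c$ for all $t\le R$. The reverse inequality for $t\ge p_c$ is the standard bound $E(p)\le E(p-k)+|k|$. To obtain it, add to a trial state for $H(p-k)$ one photon whose normalized wave function concentrates at $k$. This proves that $E$ is linear on $[p_c,R]$.

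Keep $v=1$. Suppose that $K_{\R^3}(q)$ has a normalized ground state $\Psi$, where $q=(t-1)u$ and $p_c<t\le R$. Then $f(q)=G_*$ and $q\ne q_*$. Write $P_{(j)}=P_{\{\om<\e_j\}}$. By Lemma \ref{crude} and \eqref{leak},
\[
\langle\Psi,N_l(q-P_{(l)})\Psi\rangle\le C'\e_l^{1/3},
\]
with $C'$ independent of $l$. Take $l=4j$, and iterate \eqref{comp} from scale $l$ back to scale $j$. This gives
\[
\langle\Psi,N_j(q-P_{(j)})\Psi\rangle\le\theta\e_j+C'2^{3j}\e_{4j}^{1/3}=(\theta+o(1))\e_j\qquad(j\to\infty).
\]
On the other hand, the probability that $\Psi$ contains no photon with $\om<\e_j$ tends to $1$, and $q\notin B_j$ for large $j$. By (III) and \eqref{well}, the left side is at least $(c_0-o(1))\e_j$. Since $\theta<c_0$, this is a contradiction.

\subsection{Proof of part C}
Fix a small $\delta>0$. By Lemma \ref{anom}, there are $j_\delta$ and $\sigma_\delta>0$ such that, for all sufficiently small $g$,
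\[
\log\frac{m_{j+1}}{m_j}=4\pi g^2(1+O(\delta))\log L\qquad\text{whenever }j\ge j_\delta,\ \sigma_j\le\sigma_\delta .
\]
For $v<1$, let $J$ be the first index with $\sigma_J>\sigma_\delta$. Then $J\to\infty$ as $v\uparrow1$. Below, $O(1)$ denotes a quantity that is bounded as $v\uparrow1$, at fixed $g$ and $\delta$.

The $\sigma_j$ grow geometrically. So only $O(1)$ steps lie between $J$ and the range of \eqref{tail}, and the bounds in \eqref{tail} have a sum that is $O(1)$. Hence
\[
\log m(v)=\log m_J+O(1)=4\pi g^2(1+O(\delta))\log\frac1{\e_J}+O(1).
\]
The definition of $J$ gives
\[
\log\frac1{1-v}=\frac12\log\frac{m_J}{\e_J}+O(1).
\]
Therefore,
\[
\log m(v)=8\pi g^2\big(1+O(\delta+g^2)\big)\log\frac1{1-v}+O(1).
\]
Since $p_c-p(v)=\int_v^1m(v')\,dv'$, we also have
\[
\log\frac1{p_c-p(v)}=(1+O(g^2))\log\frac1{1-v}+O(1).
\]
As $\mren(p(v)u)=m(v)$ and $\delta$ is arbitrary, this proves the bounds of part C near $p_c$. They extend to all $|p|<p_c$ by the continuity of $\mren$. Finally, $p_c=\int_0^1m(v)\,dv>1$, because $m\ge1$ and $m(v)\to\infty$ as $v\uparrow1$. This completes the proof of Theorem \ref{main}. \qed

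\end{document}
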